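\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathbb O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
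\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\pH}{{}^p\!H}
\DeclareMathOperator{\Perv}{Perv}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\title[Perverse sheaves on Coulomb branches]{Highest weight categories of perverse sheaves on Coulomb branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Braden and Mautner proved that perverse sheaves on a unimodular hypertoric variety form a highest weight category, and proposed that other symplectic singularities should also have Schur algebras of this kind. We prove this for the Coulomb branch of every reductive group $G$ and every representation of $G$, in all characteristics not dividing the order of the Weyl group. The direct image of the constant sheaf from any symplectic resolution is tilting. The main step is to show that integral standard sheaves coincide with intersection cohomology sheaves, a property which we show passes from any symplectic singularity to its partial resolutions. A four-dimensional example shows that the condition on the characteristic cannot be dropped.
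\end{abstract}

\maketitle

\section{Introduction}

Fix a connected complex reductive group $G$ with Weyl group $W$, a finite-dimensional representation $N$ of $G$, and an algebraically closed field $k$. Braverman, Finkelberg and Nakajima \cite{BFN} attach to $(G,N)$ an affine variety $\cM$, the Coulomb branch. It has symplectic singularities \cite{Bel}, and so finitely many symplectic leaves. We study a category $\Perv(\cM,k)$ of perverse $k$-sheaves which are locally constant along these leaves. Our main result is that $\Perv(\cM,k)$ is a highest weight category whenever $|W|$ is invertible in $k$. There is no condition on $N$. In particular, $\cM$ need not be conical, need not have a symplectic resolution, and need not carry any Hamiltonian torus action.

Two examples from modular representation theory lie behind this result. Perverse sheaves on the affine Grassmannian give the representations of a reductive group over $k$ \cite{MV}, and perverse sheaves on the nilpotent cone of $\mathfrak{gl}_n$ give the modules over the Schur algebra $S_k(n,n)$ \cite{Mau}. Braden and Mautner \cite{BM} suggested that a similar algebra should be attached to other symplectic singularities, and they constructed one for unimodular hypertoric varieties. Hypertoric varieties are Coulomb branches for which $G$ is a torus. Allowing $G$ to be arbitrary gives a much larger class, which contains the slices in simply laced affine Grassmannians, their analogues for all symmetric Kac--Moody algebras \cite{BFNq}, and many varieties unrelated to quivers. We obtain a quasi-hereditary algebra for each of them.

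\subsection{Main results}
Let $T\subset G$ be a maximal torus. The Coulomb branch carries an integrable system $\varpi\colon\cM\to\ft/W$ whose general fiber is the dual torus $T^\vee$. If $G=T$, then $T^\vee$ acts on $\cM$, and the category studied in \cite{BM} consists of $T^\vee$-equivariant sheaves. In general the torus acts only locally over the base, and we define equivariance accordingly. A \emph{period} is a holomorphic function $h$ on an analytic open set $U\subset\ft/W$ such that the Hamiltonian flow of $h\circ\varpi$ defines an action of $\mathbb R/\Z$ on $\varpi^{-1}(U)$. Let $\Perv(\cM,k)$ be the category of perverse sheaves which are constructible for the leaves and have trivial monodromy for all of these circle actions.

For a leaf $S$, with inclusion $j\colon S\to\cM$, let $\Gamma_S$ be the quotient of $\pi_1(S)$ by the normal subgroup generated by the orbits of periods. The simple objects of $\Perv(\cM,k)$ are indexed by pairs $(S,\rho)$, where $\rho$ is an irreducible representation of $\Gamma_S$.

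\begin{maintheorem}\label{thm:A}
Each group $\Gamma_S$ is finite, and its order divides a power of $|W|$. If $|W|$ is invertible in $k$, then $\Perv(\cM,k)$ is a highest weight category for the closure order on leaves, with standard objects ${}^pj_!\rho[\dim S]$. It is semisimple if $k$ has characteristic zero.
\end{maintheorem}

We deduce this from a statement with integral coefficients, in which equivariance plays no role.

\begin{maintheorem}\label{thm:B}
Let $S$ be a leaf of $\cM$, and let $\cL$ be the direct image of the constant sheaf $\Z[1/|W|]$ from a finite \'etale cover of $S$. Then the natural map
\[ {}^pj_!\cL[\dim S]\longrightarrow j_{!*}\cL[\dim S] \]
is an isomorphism. In particular, ${}^pj_!\cL[\dim S]$ is torsion-free.
\end{maintheorem}

Thus the standard objects, like Weyl modules, are reductions of simple objects in characteristic zero. For the affine Grassmannian this is \cite[Proposition 8.2]{MV}, so we call the conclusion of Theorem \ref{thm:B} the \emph{Mirkovi\'c--Vilonen property} over $\Z[1/|W|]$. Our third result applies to arbitrary symplectic singularities.

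\begin{maintheorem}\label{thm:C}
Let $f\colon Y\to X$ be a partial resolution of symplectic varieties. If $X$ has the Mirkovi\'c--Vilonen property over a ring $R\subset\Q$, then so does $Y$, and $f_*$ takes standard sheaves to sheaves with a standard filtration.

If $f\colon Y\to\cM$ is a symplectic resolution and $|W|$ is invertible in $k$, then $f_*k_Y[\dim Y]$ is a tilting object of $\Perv(\cM,k)$.
\end{maintheorem}

\begin{remark}
The excluded primes depend only on $G$. The primes at which $\Perv(\cM,k)$ is not semisimple depend on $N$, and already for $G=SL_2$ every odd prime occurs. Some exclusion is necessary: for $G=SL_2\times SL_2$ there is a Coulomb branch with a symplectic resolution for which $f_*k_Y[\dim Y]$ has no standard filtration in characteristic two. Both examples are given in Section \ref{sec:examples}.
\end{remark}

\begin{remark}
Braden and Mautner also identify the Ringel dual of their category with perverse sheaves on the Gale dual variety. We do not prove a nonabelian version of that duality, and we do not treat general Higgs branches.
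\end{remark}

\subsection{Reduction to hypertoric varieties}
The arguments of \cite{MV} and \cite{BM} use exact functors given by hyperbolic restriction. These require, on the slice to each leaf, a Hamiltonian $\C^*$-action with an isolated fixed point. Slices in Coulomb branches often have no such action; the Kleinian singularities of type $D$ are the simplest examples.

We get around this by adding $e$ copies of the adjoint representation to $N$. The new Coulomb branch is a quotient $\fM/W$ of a hypertoric variety \cite{Tel}. Scaling the new summands defines a partial resolution $Y$ of it, which contains the original Coulomb branch as an open set:
\[ \cM\hookrightarrow Y\longrightarrow \fM/W\longleftarrow\fM. \]
Hyperbolic restriction is available on $\fM$ and on the fixed loci of subgroups of $W$. We carry the Mirkovi\'c--Vilonen property from right to left in this diagram. The passage to $Y$ is Theorem \ref{thm:C}, which rests on the theory of weights. The passage to $\cM$ requires local systems on leaves of $\cM$ to extend to leaves of $Y$, and we show that any given finite cover extends once $e$ is sufficiently divisible.

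\subsection{Related work}
For slices in affine Grassmannians and for unimodular hypertoric varieties, the highest weight structure is known in all characteristics \cite{MV,BM}. The idea of obtaining it from torsion-free standard sheaves is taken from \cite{MV}. Theorem \ref{thm:C} is an analogue of the theorem of Donkin and Mathieu that good filtrations are preserved by tensor products; geometric approaches to that theorem appear in \cite{JMW,BGMRR}. Unlike the proof in \cite{BM} that resolution sheaves are tilting, ours does not need the cohomology of the fibers to vanish in odd degrees.

Along the way we check that hyperbolic restriction is $t$-exact on every affine symplectic variety (Theorem \ref{thm:exact}), as conjectured in \cite{BM} for those with a resolution. For hyperbolic stalks at the vertex of a conical symplectic resolution this is known; see \cite{Nak} and \cite[Theorem 3.4]{Kam}. The open embedding $\cM\subset Y$ comes from inverting a central monopole operator, as in \cite{KWWY}, and it is close in spirit to the description of Coulomb branches by $W$-Hilbert schemes in \cite{BF,We1}. We also use Webster's local description of the leaves \cite{We2}.

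\subsection{Contents}
Section \ref{sec:symp} proves two dimension estimates for symplectic varieties. Section \ref{sec:standard} studies the Mirkovi\'c--Vilonen property, and Section \ref{sec:proj} uses it to construct projective objects. Section \ref{sec:coulomb} applies these results to Coulomb branches and proves the main theorems. Section \ref{sec:examples} gives the two examples. Section \ref{sec:technical} contains the postponed proofs of two statements about fundamental groups of leaves.

\section{Symplectic varieties}\label{sec:symp}

\subsection{Stratifications}\label{sec:strata}
All varieties are complex and quasi-projective. A \emph{symplectic variety} is a normal irreducible variety $X$ with a symplectic form on its smooth locus which extends to a regular $2$-form $\omega_Z$ on every resolution $Z\to X$ \cite{Bea}. It is a Poisson variety with finitely many leaves, which are smooth, connected and locally closed \cite[Theorem 2.3]{Kal}. We write $\omega_S$ for the form on a leaf $S$. A \emph{partial resolution} is a projective birational Poisson morphism $f\colon Y\to X$ between symplectic varieties. It is a \emph{symplectic resolution} if $Y$ is smooth.

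Local Hamiltonian flows preserve the leaves and are transitive on each of them. The Whitney conditions hold generically and are invariant under local biholomorphisms, so the leaves form a Whitney stratification. If $f\colon Y\to X$ is a partial resolution, the flows on $X$ lift to $Y$. Hence $f$ is locally trivial over each leaf of $X$, compatibly with the leaves of $Y$.

Suppose that $X$ is affine and $H$ is a finite group of Poisson automorphisms. We stratify $X^H$ by the connected components of the sets $S^H$. These are symplectic manifolds, and the flows of $H$-invariant functions are transitive on each of them, so this is again a Whitney stratification.

The next lemma is essentially due to Kaledin.

\begin{lemma}\label{lem:forms}
Let $\pi\colon Z\to X$ be a projective resolution, $S$ a leaf, and $V\subset\pi^{-1}(S)$ a smooth subvariety. Then $\omega_Z|_V=(\pi|_V)^*\omega_S$.
\end{lemma}

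\begin{proof}
If $V$ lies in a fiber of $\pi$, this is \cite[Lemma 2.9]{Kal}. Any two resolutions are dominated by a third, so in general we may take $Z$ to be the functorial resolution, to which vector fields on $X$ lift. It is enough to treat the case where $V$ is a piece of the decomposition of $\pi^{-1}(S)$ by iterated singular loci. The lifted Hamiltonian vector fields are then tangent to $V$, and together with the tangent spaces to the fibers they span $TV$. Both forms vanish on the fibers, and both have contraction $\pi^*dh$ with the lifted Hamiltonian field of a function $h$.
\end{proof}

\subsection{Dimension estimates}
We will use the following observation twice. Let $V$ be an isotropic subvariety of a symplectic manifold $M$. Suppose that $h_1,\dots,h_n$ are functions which are constant on $V$, and that the matrix $(\{h_i,h_j\})$ is invertible along $V$. Their Hamiltonian fields span a symplectic subspace of dimension $n$ orthogonal to $TV$, so
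\begin{equation}\label{eq:linear}
2\dim V\le\dim M-n.
\end{equation}

\begin{proposition}\label{prop:semismall}
Let $f\colon Y\to X$ be a partial resolution. For leaves $S'\subset Y$ and $S\subset X$ and a point $x\in S$, we have
\[ 2\dim\bigl(f^{-1}(x)\cap S'\bigr)\le\dim S'-\dim S. \]
\end{proposition}

\begin{proof}
Let $V$ be a component of $f^{-1}(x)\cap S'$. Choose a projective resolution $Z\to Y$ and a smooth subvariety $V'\subset Z$ dominating $V$. By Lemma \ref{lem:forms} for $Y$, the form $\omega_Z|_{V'}$ is the pullback of $\omega_{S'}$. By the same lemma for $X$, it is zero. So $V$ is isotropic. Now apply \eqref{eq:linear} to the pullbacks of $\dim S$ functions on $X$ whose matrix of brackets is invertible at $x$.
\end{proof}

Taking $S$ to be the leaf which is dense in $f(S')$, we see that $\dim S=\dim S'$, and that $S'\cap f^{-1}(S)\to S$ is a finite \'etale cover.

Now let $X$ be affine, and let $H\times\C^*$ act on $X$ by Poisson automorphisms, with $H$ finite. For a fixed point $x$, put
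\[ \Lambda_x=\{y\in X^H\mid \lim_{t\to0}t\cdot y=x\}. \]

\begin{proposition}\label{prop:attracting}
Let $S$ be the leaf containing $x$, and let $\Sigma$ be the component of $S^{H\times\C^*}$ containing $x$. For every stratum $\Sigma'$ of $X^H$ we have
\[ 2\dim(\Lambda_x\cap\Sigma')\le\dim\Sigma'-\dim\Sigma. \]
\end{proposition}

\begin{proof}
Let $V$ be a component of $\Lambda_x\cap\Sigma'$, and let $\pi\colon Z\to X$ be an equivariant projective resolution. Every point over $V$ has a limit in $\pi^{-1}(x)$. So $V$ is dominated by a smooth subvariety $V'$ of the attracting set $q\colon F^+\to F$ of some fixed component $F\subset Z$, and $q(V')\subset\pi^{-1}(x)$. The form $\omega_Z$ is invariant, and letting $t\to0$ gives $\omega_Z|_{F^+}=q^*(\omega_Z|_F)$. Lemma \ref{lem:forms} now shows first that $\omega_Z|_{V'}=0$, and then that $V$ is isotropic.

There are $\dim\Sigma$ functions on $X$, invariant under $H\times\C^*$, whose matrix of brackets is invertible at $x$. They and their brackets are constant on $\Lambda_x$, and their Hamiltonian fields are tangent to $\Sigma'$. So \eqref{eq:linear} applies with $M=\Sigma'$.
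\end{proof}

\section{Standard sheaves}\label{sec:standard}

\subsection{The Mirkovi\'c--Vilonen property}
Let $X$ be a variety with a Whitney stratification by connected subvarieties. We use the classical topology and the middle perversity, and all functors are derived. Unless we say otherwise, sheaves are constructible for the given stratification. For a local system $\cL$ on a stratum $j\colon S\to X$, put
\[ \Delta(S,\cL)={}^pj_!\cL[\dim S],\qquad\nabla(S,\cL)={}^pj_*\cL[\dim S]. \]
The image of the natural map from the first to the second is $\IC(S,\cL)$.

Let $R$ be a subring of $\Q$. A \emph{permutation local system} on $S$ is the direct image of the constant sheaf $R$ from a finite \'etale cover. A \emph{standard sheaf} over $R$ is one of the form $\Delta(S,\cL)$ with $\cL$ a permutation local system.

\begin{definition}
The stratified variety $X$ has the \emph{Mirkovi\'c--Vilonen property}, or \emph{MV property}, over $R$ if $\Delta(S,\cL)\to\nabla(S,\cL)$ is injective for every stratum $S$ and every permutation local system $\cL$.
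\end{definition}

Since ${}^pj_*$ is left exact, $\nabla(S,\cL)$ is torsion-free. So the condition says that $\Delta(S,\cL)$ is torsion-free and that
\[ K(S,\cL):=\ker\bigl(\Delta(S,\cL\otimes\Q)\to\IC(S,\cL\otimes\Q)\bigr) \]
is zero. We will detect this kernel using the weights of mixed Hodge modules \cite{Sai}. Recall that $g_!$ and $g^*$ preserve upper bounds on weights, and that the top compactly supported cohomology $H_c^{2n}$ of an $n$-dimensional variety is pure of weight $2n$.

\begin{lemma}\label{lem:weights}
The mixed Hodge module $K(S,\cL)$ has weights less than $\dim S$.
\end{lemma}

\begin{proof}
The weights of $\Delta(S,\cL\otimes\Q)$ are at most $\dim S$. Its quotient of weight $\dim S$ is semisimple and has no summand supported off $S$, so it equals $\IC(S,\cL\otimes\Q)$.
\end{proof}

\subsection{Morse functors}
Return to the setting of Proposition \ref{prop:attracting}. Let $g\colon X^+\to X^H$ be the inclusion of the attracting set, and let $q\colon X^+\to X^{H\times\C^*}$ be the limit map. The hyperbolic restriction functor is $\Phi=q_!g^*$. Its stalk at $x$ is $R\Gamma_c(\Lambda_x,-)$.

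\begin{theorem}\label{thm:exact}
The functor $\Phi$, from complexes constructible for the strata of $X^H$ to algebraically constructible complexes on $X^{H\times\C^*}$, is right $t$-exact with any coefficients. With coefficients in a field it is $t$-exact.
\end{theorem}

\begin{proof}
If $\cF\in{}^pD^{\le0}$, then Proposition \ref{prop:attracting} shows that $H^i_c(\Lambda_x\cap\Sigma',\cF)=0$ for $i>-\dim\Sigma$ and all $\Sigma'$. This gives right exactness. Over a field, which we may take to be algebraically closed, the constructible category is generated by the extensions by zero of irreducible local systems on strata. These are weakly $\C^*$-equivariant. Hence \cite[Theorem 1]{Br} identifies the Verdier dual of $\Phi$ with hyperbolic restriction for the opposite action, and this gives left exactness.
\end{proof}

\begin{proposition}\label{prop:torus}
Let $X$ be an affine symplectic variety and $H$ a finite group of Poisson automorphisms. Suppose that for each stratum $\Sigma$ of $X^H$ there is a Poisson action of $\C^*$ on $X$, commuting with $H$, such that $\ol\Sigma$ is an irreducible component of $X^{H\times\C^*}$. Then $X^H$ has the MV property over $\Z$.
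\end{proposition}

\begin{proof}
Fix a standard sheaf $\Delta=\Delta(\Sigma',\cL)$ and a prime $p$. Put $K=K(\Sigma',\cL)$, and let $\Delta[p]=\pH^{-1}(\Delta\otimes^L\FF_p)$ be the kernel of $p$ on $\Delta$. We must show that both vanish.

For a stratum $\Sigma$, choose an action as in the statement and a general point $x\in\Sigma$, and put
\[ \Psi=R\Gamma_c(\Lambda_x,-)[-\dim\Sigma]. \]
By Theorem \ref{thm:exact}, each of the finitely many perverse sheaves over $\Q$ or $\FF_p$ which appear below is sent by $\Psi$ to a complex concentrated in degree zero. If $\Sigma$ is open in the support of a perverse sheaf, then $\Lambda_x$ meets that support only in $x$, so $\Psi$ does not kill the sheaf. It is therefore enough to prove that $\Psi(K)=\Psi(\Delta[p])=0$ for every $\Sigma$.

Let $n=\dim\Sigma'-\dim\Sigma$. By right exactness,
\[ H^0\Psi(\Delta)=H^n_c(\Lambda_x\cap\Sigma',\cL). \]
This is the degree $n$ compactly supported cohomology of a variety of dimension at most $n/2$. So it is a free abelian group, and it is pure of weight $n$. Its rationalization contains $\Psi(K)$, which has weights less than $n$ by Lemma \ref{lem:weights}. Thus $\Psi(K)=0$.

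Write $\Psi(\Delta)\cong H^0\Psi(\Delta)\oplus C$, where $C$ lives in negative degrees. By exactness over $\Q$, the cohomology of $C$ is finite, so $C\otimes^L\FF_p$ has Euler characteristic zero. By exactness over $\FF_p$, this complex is $\Psi(\Delta[p])$ placed in degree $-1$. Hence $\Psi(\Delta[p])=0$.
\end{proof}

\subsection{Finite quotients}\label{sec:quotients}
Let a finite group $W$ act by Poisson automorphisms on an affine symplectic variety $X$. Then $X/W$ is a symplectic variety \cite[Proposition 2.4]{Bea}. At a point $x$ of a leaf $S$, the Hamiltonian fields of invariant functions span $(T_xS)^{W_x}$. So the leaves of $X/W$ are the images of the nonempty sets
\[ \Sigma^\circ=\{x\in\Sigma\mid W_x=H\}, \]
where $H\subset W$ and $\Sigma$ is a stratum of $X^H$. The map from $\Sigma^\circ$ to its image is a Galois cover of degree dividing $|W|$. The complement $\Sigma\smallsetminus\Sigma^\circ$ is a finite union of proper symplectic submanifolds, so it has codimension at least two.

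\begin{proposition}\label{prop:quotient}
If $X^H$ has the MV property over $\Z$ for every $H\subset W$, then $X/W$ has the MV property over $\Z[1/|W|]$.
\end{proposition}

\begin{proof}
Let $\cL$ be a permutation local system on the image of $\Sigma^\circ$, and let $q\colon\ol\Sigma\to X/W$ be the quotient map. The pullback of $\cL$ to $\Sigma^\circ$ extends to a permutation local system $\cL'$ on $\Sigma$. Since the complement has codimension at least two, both ${}^pj_!$ and ${}^pj_*$ for $\Sigma^\circ\subset\Sigma$ produce this extension. The map $q$ is finite, and $\cL$ is a direct summand of $q_*q^*\cL$. So the map whose injectivity we need is a direct summand of the image of $\Delta(\Sigma,\cL')\to\nabla(\Sigma,\cL')$ under the exact functor $q_*$.
\end{proof}

\subsection{Partial resolutions}

\begin{theorem}\label{thm:descent}
Let $f\colon Y\to X$ be a partial resolution, and suppose that $X$ has the MV property over $R$. Then for each standard sheaf $\Delta$ on $Y$, the perverse sheaf $f_*\Delta$ has a filtration whose subquotients are standard sheaves. Moreover, $Y$ has the MV property over $R$.
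\end{theorem}

\begin{proof}
Step 1: $f_*$ is exact and faithful on perverse sheaves. By Proposition \ref{prop:semismall}, $f$ is stratified semismall, so $f_*$ is exact \cite[Lemma 4.3]{MV}. Given $\cF\ne0$, let $S'$ be a leaf of maximal dimension in its support, and let $x$ be a general point of $f(S')$. The same proposition shows that $f^{-1}(x)$ meets the support in a finite set. So $(f_*\cF)_x\ne0$.

Step 2: the filtration. Let $\Delta=\Delta(S',\cL)$ and $d=\dim S'$. Let $S''\to S'$ be the cover defining $\cL$, let $g\colon S''\to X$ be its composite with $f$, and put $\cG=g_!R[d]$. Then $\cG\in{}^pD^{\le0}$ and $\pH^0\cG=f_*\Delta$.

Number the leaves of $X$ so that each $Z_i=S_i\cup S_{i+1}\cup\cdots$ is closed, and put $\cG_i=\cG|_{Z_i}$. The decomposition $Z_i=S_i\sqcup Z_{i+1}$ gives an exact sequence
\[ \pH^{-1}\cG_{i+1}\xrightarrow{\ \partial\ }\Delta(S_i,\cE_i)\longrightarrow\pH^0\cG_i\longrightarrow\pH^0\cG_{i+1}\longrightarrow0, \]
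where $\cE_i$ has stalk $H_c^{d-\dim S_i}(g^{-1}(x),R)$ at $x\in S_i$. By Proposition \ref{prop:semismall}, this stalk has a basis indexed by the components of $g^{-1}(x)$ of dimension $(d-\dim S_i)/2$. So $\cE_i$ is a permutation local system, pure of weight $d-\dim S_i$.

By the hypothesis on $X$, the target of $\partial$ is torsion-free, and its rationalization is an intersection cohomology sheaf, pure of weight $d$. The rationalization of the source has weights at most $d-1$, because $\cG_{i+1}\otimes\Q$ has weights at most $d$. Therefore $\partial=0$, and we have the required filtration.

Step 3: the MV property. Step 2 shows that $f_*\Delta$ is torsion-free, and rationally pure of weight $d$. By Step 1, $\Delta$ is torsion-free. The subobject $f_*K(S',\cL)$ of $f_*\Delta\otimes\Q$ has weights less than $d$ by Lemma \ref{lem:weights}, so it vanishes. By Step 1 again, $K(S',\cL)=0$.
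\end{proof}

\section{Projective objects}\label{sec:proj}

\subsection{Equivariant sheaves}
Let $X$ be a stratified variety, and fix a collection of circle actions on open subsets of $X$, each preserving the strata. For such an action on $U$, the pullback of a constructible complex $\cF$ along the action map $\mathbb R\times U\to U$ is canonically isomorphic to its pullback along the projection \cite[Proposition 2.7.8]{KS}. At time one this gives a \emph{monodromy} automorphism of $\cF|_U$, natural in $\cF$.

Let $\Perv(X,R)$ be the full subcategory of perverse sheaves of $R$-modules on which all these automorphisms are trivial. By naturality it is closed under subquotients and direct sums. Let $\Gamma_S$ be the quotient of $\pi_1(S)$ by the normal subgroup generated by the orbits of the circle actions. If $S$ is open in the support of an object of $\Perv(X,R)$, then the restriction to $S$ is a representation of $\Gamma_S$. Conversely, if $\cL$ is a representation of $\Gamma_S$, then $\Delta(S,\cL)$ and $\nabla(S,\cL)$ lie in $\Perv(X,R)$, because their endomorphisms over $U$ are determined on $S\cap U$.

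\subsection{Construction of projective covers}

\begin{theorem}\label{thm:hw}
Suppose that $X$ has the MV property over $\Z[1/n]$, that each $\Gamma_S$ is finite, and that $n$ and all the orders $|\Gamma_S|$ are invertible in $k$. Then $\Perv(X,k)$ is a highest weight category for the closure order, whose standard objects are the $\Delta(S,\rho)$ with $\rho$ an irreducible $k\Gamma_S$-module. It is semisimple if $k$ has characteristic zero.
\end{theorem}

\begin{proof}
In characteristic zero, the MV property and Verdier duality show that each simple object is both standard and costandard. So there are no extensions between simple objects on different strata. There are none on the same stratum because $\Gamma_S$ is finite.

Now let $k$ have characteristic $p$, and let $\OO$ be its ring of Witt vectors. We identify $\Perv(X,k)$ with the category of objects of $\Perv(X,\OO)$ killed by $p$. For $\lambda=(S,\rho)$, lift $\rho$ to a projective $\OO\Gamma_S$-module, and let $\Delta_\lambda$ and $\nabla_\lambda$ be the resulting objects over $\OO$. Write $\Delta_\lambda(k)$, $\nabla_\lambda(k)$ and $L_\lambda$ for the standard, costandard and simple objects over $k$.

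Step 1: reduction modulo $p$. The lift of $\rho$ is a summand of a permutation module. So the MV property and its Verdier dual over $\Q$ give an exact sequence
\[ 0\to\Delta_\lambda\to\nabla_\lambda\to C_\lambda\to0 \]
in which the first two terms are torsion-free and $C_\lambda$ is torsion, hence of finite length. In particular $\Delta_\lambda/p$ and $\nabla_\lambda/p$ have the same length. Since ${}^pj_!$ is right exact and ${}^pj_*$ is left exact, we have $\Delta_\lambda/p=\Delta_\lambda(k)$ and $\nabla_\lambda/p\subset\nabla_\lambda(k)$. Writing $\lambda^*=(S,\rho^*)$ and using duality over $k$, we find
\[ \operatorname{length}\nabla_\lambda(k)\ge\operatorname{length}\Delta_\lambda(k)=\operatorname{length}\nabla_{\lambda^*}(k). \]
Exchanging $\lambda$ and $\lambda^*$ shows that equality holds. Therefore $\nabla_\lambda/p=\nabla_\lambda(k)$, and there is an exact sequence
\begin{equation}\label{eq:simple}
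0\to L_\lambda\to\nabla_\lambda(k)\to C_\lambda/p\to0.
\end{equation}

Step 2: the induction. Below, $\Ext^1$ is computed in $\Perv(X,\OO)$. By induction on the number of strata, we construct objects $P_\lambda$ of this category such that
\begin{enumerate}
\item[(a)] $P_\lambda$ maps onto $\Delta_\lambda$, with kernel filtered by objects $\Delta_\mu$ on strictly larger strata, and
\item[(b)] $\dim\Hom(P_\lambda,L_\mu)=\delta_{\lambda\mu}$ and $\Ext^1(P_\lambda,L_\mu)=0$ for all $\mu$.
\end{enumerate}
By (b), the functor $\Hom(P_\lambda,-)$ is exact on torsion objects, and $P_\lambda/p$ is a projective cover of $L_\lambda$ in $\Perv(X,k)$. Since the $\Delta_\mu$ are torsion-free, the filtration in (a) reduces to a standard filtration of $P_\lambda/p$. So (a) and (b) prove the theorem.

Let $S$ be an open stratum, with complement $Z$. If $\lambda$ lives on $S$, take $P_\lambda=\Delta_\lambda$; then (b) holds by adjunction. Otherwise, let $P'$ be the object already constructed for $\lambda$ on $Z$. For each $\mu$ on $S$, choose a minimal generating set of the $\OO$-module $\Hom(P',C_\mu)$, with $n_\mu$ elements. These define a map $P'\to\bigoplus_\mu C_\mu^{n_\mu}$. Let $P_\lambda$ be its fiber product with $\bigoplus_\mu\nabla_\mu^{n_\mu}$. It is a subobject of a sum of equivariant objects, so it is equivariant, and it fits into an exact sequence
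\[ 0\to\bigoplus_\mu\Delta_\mu^{n_\mu}\to P_\lambda\to P'\to0. \]
We have $n_\mu=0$ unless $L_\lambda$ is a composition factor of $C_\mu$, which is supported on $\ol S\smallsetminus S$. This gives (a).

Step 3: proof of (b). For a simple object $L$ on $Z$ and $\mu$ on $S$, we have $\Hom(\Delta_\mu,L)=\Ext^1(\Delta_\mu,L)=0$. So (b) for $L$ follows from the same property of $P'$.

Now take $\mu$ on $S$. An extension of $P_\lambda$ by $\nabla_\mu(k)$ splits over $S$, because $P_\lambda|_S$ is a projective $\OO\Gamma_S$-module. By adjunction it splits on $X$. So \eqref{eq:simple} identifies $\Hom(P_\lambda,L_\mu)$ and $\Ext^1(P_\lambda,L_\mu)$ with the kernel and cokernel of
\[ \Hom(P_\lambda,\nabla_\mu(k))\to\Hom(P_\lambda,C_\mu/p)=\Hom(P',C_\mu/p)=\Hom(P',C_\mu)/p. \]
The last equality holds because $\Hom(P',-)$ is exact on torsion objects supported on $Z$. The source has a basis given by the $n_\mu$ projections $P_\lambda\to\nabla_\mu$. These are sent to the chosen generators, which form a basis of the target. So the map is an isomorphism.
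\end{proof}

\section{Coulomb branches}\label{sec:coulomb}

\subsection{Recollections}
Write $\cM(G,N)=\Spec\cA(G,N)$. We use the following known facts.

\begin{enumerate}
\item[(C1)] The variety $\cM(G,N)$ is symplectic \cite{Bel}. The map $\varpi$ is given by a Poisson commutative subalgebra $\C[\ft]^W\subset\cA(G,N)$. The algebra $\cA(G,N)$ is graded by $\pi_1(G)$, so each character $\chi$ of $G$ defines a $\C^*$-action. This action is Hamiltonian, with moment map $\chi\in\C[\ft]^W$ \cite[\S3]{BFN}.

\item[(C2)] The algebra $\cA(G,N)$ is filtered by dominant coweights $\lambda$, and the associated graded pieces are free of rank one over $\C[\ft]^{W_\lambda}$, with generators $r^\lambda$. When $\lambda$ is central, $r^\lambda$ is an element of $\cA(G,N)$, of degree $\lambda$. For another representation $V$, there is an injective map of Poisson $\C[\ft]^W$-algebras $\cA(G,N\oplus V)\to\cA(G,N)$, respecting the filtration and grading. On associated graded algebras it is given by
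\[ r^\lambda\mapsto\prod_\varphi\varphi^{\max(0,-\langle\varphi,\lambda\rangle)}\cdot r^\lambda, \]
where $\varphi$ runs over the weights of $V$, with multiplicity \cite[\S\S4--6]{BFN}.

\item[(C3)] There is an isomorphism $\cA(G,N\oplus V)\cong\cA(G,N\oplus V^*)$ of Poisson $\C[\ft]^W$-algebras which sends $r^\lambda$ to $\pm r^\lambda$ for central $\lambda$ \cite[\S6(viii)]{BFN}.

\item[(C4)] There is an isomorphism $\cM(G,N\oplus\fg)\cong\cM(T,N)/W$ over $\ft/W$ \cite[Theorem 6]{Tel}. It is Poisson, since it is compatible with the birational identification of both sides with $T^*T^\vee/W$.

\item[(C5)] Let $a\in\ft$ have centralizer $G_a$. Over small analytic neighborhoods of $a$, the Poisson varieties $\cM(G,N)$ and $\cM(G_a,N^a)$ are isomorphic. The isomorphism commutes with $\varpi$, and for $\lambda$ central in $G$ it matches the elements $r^\lambda$ up to invertible functions on the base \cite[Lemma 2.1]{We2}.

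\item[(C6)] For each leaf $S$, there is an intersection $\fa\subset\ft$ of weight hyperplanes of $N$ such that $\varpi(S)$ is dense in the image of $\fa$, and $\dim S=2\dim\fa$. Let $A\subset T$ be the subtorus with Lie algebra $\fa$, and let $L$ be its centralizer. Every leaf of $\cM(L,N^A)$ lying over $\fa$ is closed, and $\varpi$ and the functions $r^\eta$, $\eta\in X_*(A)$, make it a finite \'etale cover of $\fa\times A^\vee$.
\end{enumerate}

The first sentence of (C6) is \cite[Lemma 3.2]{We2}. The rest follows from \cite[Lemma 2.3]{We2}, which presents $\cM(L,N^A)$ as a free quotient of $\cM(L/A,N^A)\times T^*\bar A^\vee$ by a finite group, for a torus $\bar A$ isogenous to $A$. The leaves in question are the images of sets $\{\mathrm{pt}\}\times T^*\bar A^\vee$.

By (C1) and (C5), the function $2\pi\sqrt{-1}\,\chi$ is a period near $a$ for every character $\chi$ of $G_a$.

We also need a consequence of (C2), which appears in \cite{KWWY}. Suppose that $\xi$ is a central cocharacter which acts trivially on $N$ and with positive weights on $V$. Then
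\begin{equation}\label{eq:invert}
\cA(G,N\oplus V)[1/r^\xi]=\cA(G,N).
\end{equation}
Indeed, $r^\xi$ maps to a unit, and for each $\lambda$ the product in (C2) attached to $\lambda+n\xi$ equals $1$ when $n$ is large.

\subsection{Fixed loci in hypertoric varieties}
Let $\fM=\cM(T,N)$. Its coordinate ring is $\bigoplus_\lambda\C[\ft]r^\lambda$, and it carries an action of $T^\vee\rtimes W$, with moment map $\mu\colon\fM\to\ft$. For $H\subset W$, let $T_H$ be the identity component of $(T^\vee)^H$. It acts on $\fM^H$, with moment map $\mu\colon\fM^H\to\ft^H$.

\begin{proposition}\label{prop:hypertoric}
Let $\Sigma$ be a stratum of $\fM^H$, of dimension $2d$.
\begin{enumerate}
\item[(a)] The map $\mu$ sends $\Sigma$ dominantly to an affine subspace $\fa_\Sigma$ of dimension $d$. Its fibers are finite unions of $T_H$-orbits of dimension at most $d$.
\item[(b)] The closure $\ol\Sigma$ is an irreducible component of the fixed locus in $\fM^H$ of a cocharacter of $T_H$.
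\end{enumerate}
\end{proposition}

\begin{proof}
The coordinate ring of a fiber of $\mu$ on $\fM$ has one-dimensional weight spaces, so the fiber consists of finitely many $T^\vee$-orbits. The $H$-fixed points in such an orbit form finitely many $T_H$-orbits.

Let $T_\Sigma$ be the identity component of the kernel of the action of $T_H$ on $\Sigma$, and put $d'=\dim T_H/T_\Sigma$. Let $Z$ be the connected component of $(\fM^H)^{T_\Sigma}$ containing $\Sigma$. The moment map of $T_\Sigma$ is locally constant on the intersection of $Z$ with each leaf, and hence constant on $Z$. So $\mu(Z)$ lies in an affine subspace of dimension $d'$. The fibers of $\mu|_Z$ have dimension at most $d'$, and so $\dim Z\le2d'$. On the other hand, a general orbit in $\Sigma$ is isotropic of dimension $d'$, so $d'\le d$. Thus $d=d'$ and $\dim Z=\dim\Sigma$. This proves (a), and (b) follows by taking a general cocharacter of $T_\Sigma$.
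\end{proof}

Combining this with Propositions \ref{prop:torus} and \ref{prop:quotient} gives the following.

\begin{corollary}\label{cor:abelian}
The quotient $\fM/W$ has the MV property over $\Z[1/|W|]$.\qed
\end{corollary}

\subsection{Adding adjoint matter}\label{sec:adjoint}
Put $\cM=\cM(G,N)$ and $\cA=\cA(G,N)$, and fix $e\ge1$. Let $\wt G=G\times\C^*$. Let $\xi$ be the standard cocharacter of the second factor, $m$ the coordinate on its Lie algebra, and $\C_1$ its standard representation. Define
\[ \wt\cM=\Spec\wt\cA=\cM\bigl(\wt G,\ N\oplus(\fg\otimes\C_1)^{\oplus e}\bigr),\qquad r=r^\xi. \]
By \eqref{eq:invert}, we have $\wt\cA[r^{-1}]=\cA[m,r^{\pm1}]$. In other words, the open set $\{r\ne0\}$ is $\cM\times T^*\C^*$.

The second factor of $\wt G$ gives a grading $\wt\cA=\bigoplus_{n\in\Z}\wt\cA_n$, that is, a $\C^*$-action with moment map $m$. By \cite[Proposition 3.18]{BFN} and (C4), its affine Hamiltonian reduction is
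\[ X=\Spec(\wt\cA_0/m)=\cM(G,N\oplus\fg^{\oplus e})=\cM(T,N\oplus\fg^{\oplus(e-1)})/W. \]
Let $\wt Y$ be the open subscheme of $\{m=0\}\subset\wt\cM$ on which some homogeneous function of positive degree is nonzero, and put
\[ Y=\wt Y/\C^*=\Proj\bigoplus_{n\ge0}\wt\cA_n/m. \]

\begin{proposition}\label{prop:embedding}
The map $f\colon Y\to X$ is a partial resolution, and the open set $\{r\ne0\}\subset Y$ is isomorphic to $\cM$ as a Poisson variety over $\ft/W$.
\end{proposition}

\begin{proof}
The second statement follows from the description of $\wt\cA[r^{-1}]$. For $n\ge0$, the associated graded of the map $\wt\cA_n/m\to\cA r^n$ is multiplication by $\prod_\alpha\alpha^{e\max(0,-n-\langle\alpha,\lambda\rangle)}$, where $\alpha$ runs over the weights of $\fg$. The zero weights occur with exponent zero, so this map is injective. For $n=0$ it is an isomorphism away from the root hyperplanes. Thus $Y$ is integral, and $f$ is projective and birational. As a Hamiltonian reduction, $Y$ is Poisson, and so is $f$.

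If $s$ is homogeneous of positive degree, then $\{m,\log s\}$ is a nonzero constant. The flow of $\log s$ therefore identifies $\wt\cM$ locally with the product of $\wt Y$ and a disc. So $\wt Y$ and $Y$ are normal. The form on $X$ extends to every resolution of $Y$, and hence to the smooth locus of $Y$. There it is inverse to the Poisson bivector, since this holds on a dense open set. So $Y$ is a symplectic variety.
\end{proof}

For a leaf $S$ of $\cM$, we write $S_Y$ for the leaf of $Y$ which contains $S$ as a dense open set.

\begin{corollary}\label{cor:fibers}
On a leaf $S$ of any Coulomb branch, the fibers of $\varpi$ have dimension at most $\frac12\dim S$.
\end{corollary}

\begin{proof}
This holds for the leaves of $X$ by Section \ref{sec:quotients} and Proposition \ref{prop:hypertoric}(a). By Proposition \ref{prop:semismall}, it then holds for $S_Y$.
\end{proof}

The next two results will be proved in Section \ref{sec:technical}.

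\begin{proposition}\label{prop:extension}
Let $S$ be a leaf of $\cM$. If a homomorphism from $\pi_1(S)$ to a group kills the $e$th power of every orbit of a period, then it factors through $\pi_1(S_Y)$.
\end{proposition}

\begin{proposition}\label{prop:finite}
For every leaf $S$ of $\cM$, the group $\Gamma_S$ is finite, and its order divides a power of $|W|$.
\end{proposition}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $e$ be the order of the monodromy group of $\cL$, and form $Y$ as above. By Proposition \ref{prop:extension}, $\cL$ extends to a permutation local system $\cL_Y$ on $S_Y$. By Corollary \ref{cor:abelian} and Theorem \ref{thm:descent}, the map $\Delta(S_Y,\cL_Y)\to\nabla(S_Y,\cL_Y)$ is injective. Its restriction to the open set $\cM$ is the map $\Delta(S,\cL)\to\nabla(S,\cL)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
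The first statement is Proposition \ref{prop:finite}. Together with Theorem \ref{thm:B}, it verifies the hypotheses of Theorem \ref{thm:hw} for the circle actions given by periods.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The first part is Theorem \ref{thm:descent}. Now let $f\colon Y\to\cM$ be a symplectic resolution, and put $\Omega=f_*k_Y[\dim Y]$. The shifted constant sheaf on $Y$ is standard, so over $\Z[1/|W|]$ its direct image is filtered by standard sheaves $\Delta(S_i,\cE_i)$. These are torsion-free, so $\Omega$ is filtered by the $\Delta(S_i,\cE_i\otimes k)$.

The circle action of a period lifts to $Y$, and the constant sheaf has trivial monodromy. Hence $\Omega$ and its subquotients lie in $\Perv(\cM,k)$. Each $\cE_i\otimes k$ is therefore a representation of $\Gamma_{S_i}$, and so it is semisimple. Thus $\Omega$ is filtered by standard objects. It is self-dual, so it is also filtered by costandard objects.
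\end{proof}

\begin{remark}
Theorem \ref{thm:hw} also applies to the empty collection of circle actions. So if $|W|$ and the orders of all the groups $\pi_1(S)$ are finite and invertible in $k$, then the category of all perverse sheaves constructible for the leaves of $\cM$ is highest weight.
\end{remark}

\section{Two examples}\label{sec:examples}

\subsection{Kleinian singularities of type $D$}
Let $G=SL_2$ and $N=(\C^2)^{\oplus n}$, with $n\ge4$. Then $\cM=\C^2/\Gamma$, where $\Gamma$ is binary dihedral of order $4(n-2)$ \cite[Lemma 6.9]{BFN}. On the open leaf $S$, the orbits of periods generate the cyclic subgroup of order $2(n-2)$. So $\Gamma_S=\Z/2$.

Let $k$ have odd characteristic $p$. For a character $\rho$ of $\Gamma_S$, the kernel of $\Delta(S,\rho)\to\IC(S,\rho)$ is the skyscraper sheaf with stalk $H^1(\Gamma,\rho)$. This vanishes for the trivial character. For the nontrivial character it is nonzero exactly when $p$ divides $n-2$. So $\Perv(\cM,k)$ is semisimple if and only if $p\nmid n-2$.

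\subsection{A resolution sheaf which is not tilting}
Let $G=SL_2\times SL_2$ and $N=(\C^2\otimes\C^2)\oplus\fg$. By (C4), $\cM=\cM(T,\C^2\otimes\C^2)/W$. The weights of $\C^2\otimes\C^2$ have the form $\pm z_1,\pm z_2$, and they identify the coweight lattice with the pairs of integers of even sum. So $\cA(T,\C^2\otimes\C^2)$ is the subring of
\[ \bigotimes_{j=1,2}\C[x_j,y_j,z_j]/(x_jy_j+z_j^2) \]
spanned by the monomials of even total degree in the $x_j$ and $y_j$. Substituting $(x_j,y_j,z_j)=(s_j^2,-t_j^2,s_jt_j)$ and lifting the action of $W$, we find
\[ \cM=\C^4/\Gamma,\qquad\Gamma=\{(a,b)\in Q_8\times Q_8\mid a=\pm b\}\rtimes S_2, \]
where $Q_8\subset SL_2$ is the quaternion group. This group $\Gamma$ has order $32$, and $\cM$ has a symplectic resolution \cite{BS}. The group is generated by ten symplectic reflections, which form five conjugacy classes and whose fixed planes meet pairwise only at $0$. Its abelianization is $(\Z/2)^4$.

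Let $\ell=S^7/\Gamma$ be the link of the origin. It is a rational homology sphere, and it is simply connected because $\Gamma$ is generated by elements with fixed points \cite{Arm}. So $H^1(\ell,\Z)=H^2(\ell,\Z)=0$. The links of the five two-dimensional leaves are connected. It follows that $\Z_\cM[4]$ is perverse. Its restriction to the singular locus lies in ${}^pD^{\le-2}$, so it is the standard sheaf $\Delta$ of the open leaf \cite[1.4.23--24]{BBD}.

The Leray spectral sequence for the map from the Borel construction of $S^7$ to $\ell$ gives an exact sequence
\[ \FF_2^4=H^1(\Gamma,\FF_2)\longrightarrow\FF_2^5\longrightarrow H^2(\ell,\FF_2). \]
The middle term has one summand $H^1(\Z/2,\FF_2)$ for each two-dimensional leaf. Hence $H^2(\ell,\FF_2)\ne0$, and $\Delta\otimes^L\FF_2$ is not perverse. So $\Delta$ has $2$-torsion, and Theorem \ref{thm:B} fails over $\Z$ even for the constant local system.

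The integral resolution sheaf $\Omega$ is torsion-free, since its reductions are perverse. So the natural map $\Delta\to\Omega$ kills the torsion of $\Delta$, and $\Delta/2\to\Omega/2$ is not injective. If $\Omega/2$ had a standard filtration, then $\Delta/2$ would be a subobject of it, because $\Delta/2$ has no extensions by sheaves supported on the singular locus. So $\Omega/2$ has no standard filtration.

\section{Technical proofs}\label{sec:technical}

Fix a leaf $S$ of $\cM$, and let $\fa$, $A$ and $L$ be as in (C6). We keep the notation of Section \ref{sec:adjoint}.

\subsection{Proof of Proposition \ref{prop:extension}}
Let $\wh S$ be the leaf of $\wt\cM$ whose intersection with $\{r\ne0\}$ is $S\times T^*\C^*$.

\begin{lemma}\label{lem:meridian}
Let $D\subset\wh S$ be a prime divisor on which $r$ vanishes. A small loop around $D$ projects to a loop in $S$ which is freely homotopic to the $e$th power of an orbit of a period.
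\end{lemma}

\begin{proof}
Step 1: localization. By (C2) we have $r\cdot r^{-\xi}=\prod_\alpha(m+\alpha)^e$, where $\alpha$ runs over the weights of $\fg$. Corollary \ref{cor:fibers}, applied to $\wt\cM$, shows that $\varpi(D)$ has codimension at most one in the image of $\fa\oplus\C$. So $D$ dominates the image of a hyperplane
\[ \fb=\{z=0\}\subset\fa\oplus\C,\qquad z=m+\beta, \]
where $\beta$ is a weight of $A$ on $\fg$, possibly zero.

Let $b\in\fb$ be general. It projects to a general point of $\fa$, so its centralizer is $\wt L=L\times\C^*$. By (C5), over a small ball around $b$ we may replace $\wt\cM$ by
\[ \cM'=\cM(\wt L,N^A\oplus V^{\oplus e}),\qquad V=\fg_\beta\otimes\C_1. \]
Near a general point of $D$, the leaf $\wh S$ becomes a leaf $S'$ of $\cM'$ lying over $\fa\oplus\C$. Put $x=r^\xi$ and $y=r^{-\xi}$ on $\cM'$. Then $x$ agrees with $r$ up to a unit, and on $\ol{S'}$ we have $xy=z^c$, where $c=e\dim V$.

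Let $B\subset A\times\C^*$ be the kernel of the character $z$, so that $A\times\C^*=B\times\xi(\C^*)$. The torus $B$ is central in $\wt L$ and acts trivially on $N^A\oplus V$. So the functions $r^\eta$, $\eta\in X_*(B)$, are invertible on $\cM'$. Together with $x$, $y$ and $\varpi$, they define a morphism
\[ g\colon\ol{S'}\longrightarrow Q=\{xy=z^c\}\times\fb\times B^\vee. \]

Step 2: the map $g$ is finite. By \eqref{eq:invert} and (C3), each of the open sets $\{x\ne0\}$ and $\{y\ne0\}$ in $\cM'$ is isomorphic to $\cM(\wt L,N^A)$. So (C6), applied to the pair $(\wt G,N)$, shows that $g$ is finite \'etale over each of the corresponding open sets of $Q$. The complement of their union has codimension two in the normal affine variety $Q$. The minimal polynomial over $\C(Q)$ of any regular function on $\ol{S'}$ therefore has coefficients which are regular on all of $Q$. Since $\ol{S'}$ is affine, $g$ is finite.

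It follows that $\{x=y=0\}$ has codimension two in $\ol{S'}$. Since $x$ vanishes on $D$, the function $y$ does not.

Step 3: winding numbers. Over our ball, $S'\cap\{x\ne0\}$ is a finite cover of the product of a ball with $\C^*\times B^\vee$. So a loop in one of its components is determined up to homotopy by the winding numbers of $x$ and the $r^\eta$. Let $v$ be the order of vanishing of $z$ along $D$. By Step 2, on a small loop around $D$ these winding numbers are $cv=ev\dim V$ and $0$.

The character $\det V$ of $\wt L$ is trivial on $B$ and pairs with $\xi$ to give $\dim V$. So on an orbit of the corresponding circle action, the winding numbers are $\dim V$ and $0$. Our loop is therefore homotopic to the $(ev)$th power of such an orbit. On $\cM\times T^*\C^*$, this action is the product of a rotation of $T^*\C^*$ with the action of the period given by the character $\det\fg_\beta$ of $L$. Since $v$ times a period is a period, the lemma follows.
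\end{proof}

Let $\theta$ be a homomorphism as in the proposition. The fundamental group of $\wh S$ is the quotient of $\pi_1(S\times T^*\C^*)$ by the loops around the divisors $D$. By Lemma \ref{lem:meridian}, the pullback of $\theta$ to $\pi_1(S\times T^*\C^*)$ factors through $\pi_1(\wh S)$.

Let $E\subset\wt Y$ be the preimage of $S_Y$. Over $S$ it is $S\times\C^*$, which lies in $\wh S$ and on which $\C^*$ acts freely. Local functions on $Y$ lift to $\C^*$-invariant functions on open sets of $\wt\cM$. The flows of these lifts preserve $\wt Y$ and $\wh S$ and commute with $\C^*$, and the flows which they induce are transitive on $S_Y$. So all of $E$ lies in $\wh S$, and $E\to S_Y$ is a principal $\C^*$-bundle. We obtain a homomorphism from $\pi_1(E)$ which kills the fiber and agrees with $\theta$ over $S$. It descends to $\pi_1(S_Y)$, as required.\qed

\subsection{Proof of Proposition \ref{prop:finite}}
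We begin with the strata of Proposition \ref{prop:hypertoric}.

\begin{lemma}\label{lem:orbit}
Let $\Sigma$ be a stratum of $\fM^H$. A general fiber $O$ of $\mu\colon\Sigma\to\fa_\Sigma$ is a single $T_H$-orbit, and $\pi_1(O)\to\pi_1(\Sigma)$ is surjective.
\end{lemma}

\begin{proof}
The $T_H$-invariant functions on $\fM^H$ are spanned over $\C[\ft]$ by the $r^\lambda$ with $\sum_{h\in H}h\lambda=0$. For such $\lambda$, on $\fM^H$ we have $(r^\lambda)^{|H|}=\prod_hr^{h\lambda}\in\C[\ft]$. So if $\wh\Sigma$ is the normalization of $\ol\Sigma$, then the normal variety $\fa'=\wh\Sigma/\!/T_H$ is finite over $\fa_\Sigma$.

The complement of $\Sigma$ in $\wh\Sigma$ has codimension at least two. So does the locus in $\Sigma$ where $\mu$ is not smooth, because it is a finite union of proper fixed loci of subtori, and these are symplectic. The quotient map $\wh\Sigma\to\fa'$ is surjective, so every prime divisor of $\fa'$ is dominated by a component of the preimage of a hypersurface in $\fa_\Sigma$. This component is a divisor in $\wh\Sigma$, so its general point lies in $\Sigma$, and $\mu$ is smooth there.

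Thus $\fa'\to\fa_\Sigma$ is unramified in codimension one. By purity of the branch locus it is an isomorphism. Since $T_H$ is connected and $\wh\Sigma$ is normal, the general fiber of $\mu$ is irreducible, and so it is a single orbit. We have also shown that $\mu$ has a smooth point over the general point of every divisor in $\fa_\Sigma$. Under these two conditions, \cite[Lemma 1.5]{Nor} says that $\pi_1(O)\to\pi_1(\Sigma)\to\pi_1(\fa_\Sigma)$ is exact, and the last group is trivial.
\end{proof}

Next consider a component $F$ of a general fiber of $\varpi|_S$. By (C5) and (C6), it is a finite cover of $A^\vee$, so $\pi_1(F)\subset X^*(A)$. Given $\nu\in\pi_1(F)$, lift it to a character of $T$ and sum over the Weyl group $W_L$ of $L$. The result is a character of $L$ which restricts to $|W_L|\nu$. So $|W_L|\nu$ is represented by an orbit of a period. Hence the image of $\pi_1(F)$ in $\Gamma_S$ is a finite abelian group killed by $|W|$.

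Now take $e=1$. By Proposition \ref{prop:extension}, $\Gamma_S$ is a quotient of $\pi_1(S_Y)$. A dense open set $U\subset S_Y$ is a finite \'etale cover of a leaf $S_0$ of $X$. By Section \ref{sec:quotients}, $S_0$ has a Galois cover $\Sigma^\circ$ of degree dividing $|W|$. Let $U'$ be a component of $U\times_{S_0}\Sigma^\circ$. The image of $\pi_1(U')$ in $\Gamma_S$ is a normal subgroup of index dividing $|W|$.

A general orbit $O\subset\Sigma$ lies in $\Sigma^\circ$, since by Proposition \ref{prop:hypertoric}(a) the smaller strata of fixed loci do not dominate $\fa_\Sigma$. We have $\pi_1(\Sigma^\circ)=\pi_1(\Sigma)$. So by Lemma \ref{lem:orbit}, the preimage $O'$ of $O$ in $U'$ is connected, and $\pi_1(O')\to\pi_1(U')$ is surjective. The image of $O'$ in $S_Y$ lies in a component $F_Y$ of a general fiber of $\varpi$. This component is smooth, and $F=F_Y\cap S$ is dense in it, so $\pi_1(F)\to\pi_1(F_Y)$ is surjective. The image of $\pi_1(U')$ in $\Gamma_S$ is therefore contained in that of $\pi_1(F)$, which is finite and killed by $|W|$. The proposition follows.\qed

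\end{document}
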